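\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openproblem}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\fe}{\mathfrak f}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Var}{Var}

\title{The near-critical directed polymer in dimension $d\ge3$ scales to a black noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
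The directed polymer is a random walk on $\Z^d$ reweighted by an independent space-time environment. For $d\ge3$ it has a phase transition at an inverse temperature $\beta_c$. Under diffusive scaling its partition function becomes deterministic if $\beta\le\beta_c$ and vanishes if $\beta>\beta_c$.

We show, for bounded environments, that a third behavior lies between these two. When $\beta\downarrow\beta_c$ and time is measured in units of the inverse free energy, the polymer is tight, and every limit point is random and loses no mass on average. These limits are counterparts in $d\ge3$ of the stochastic heat equation in $d=1$ and of the critical stochastic heat flow in $d=2$. We prove that each of them is a $(d+1)$-dimensional black noise, and that it factorizes across every closed set of Hausdorff dimension less than $d+1$.
\end{abstract}

\section{Introduction}

The subject of this paper is the \emph{directed polymer in a random environment} in $d\ge3$ space dimensions, just beyond its phase transition. We consider it from the viewpoint of Tsirelson's theory of noises \cite{T04,T14}. Our main result is that the polymer has random scaling limits there, and that each of them is a \emph{black} noise.

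Informally, every space-time site carries an independent positive weight of mean one, whose strength is set by a parameter $\beta$. A random walk path receives the product of the weights it visits, and the partition function $W_n$ is the average of this product over paths of length $n$. If $\beta\to0$ at a suitable rate, the field of partition functions converges for $d=1$ to the stochastic heat equation (Alberts, Khanin and Quastel \cite{AKQ}), and for $d=2$ to the critical stochastic heat flow (Caravenna, Sun and Zygouras \cite{CSZ}).

For $d\ge3$ the transition occurs at some $\beta_c>0$. For $\beta\le\beta_c$, spatial averages of the partition function obey a law of large numbers. Their vanishing fluctuations were studied by Lygkonis and Zygouras \cite{LZ} and by Junk \cite{J2}, among others. For $\beta>\beta_c$, Junk and Lacoin \cite{JL1} proved that $W_n$ decays like $e^{-n/N}$, with a finite \emph{correlation length} $N=N(\beta)$. Random limits in $d\ge3$ are known for other models, such as the heavy-tailed polymer of Berger and Lacoin \cite{BL}, whose limit is driven by a L\'evy noise. To our knowledge none has been obtained at the transition of the usual model. The constructions for $d\le2$ rest on second moments, and for $d\ge3$ these grow exponentially before $\beta_c$ is reached.

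A \emph{noise} assigns a $\sigma$-field to each rectangle of a Euclidean space in such a way that
\begin{itemize}
\item disjoint rectangles receive independent $\sigma$-fields,
\item the assignment is stationary,
\item no information is lost when a rectangle is cut in two.
\end{itemize}
A nontrivial noise is \emph{black} if no nonzero observable is a sum of contributions of arbitrarily small rectangles, so that it contains no Gaussian or Poisson noise. Tsirelson and Vershik \cite{TV} discovered black noises on the line. Three scaling limits are known to give black noises on the plane: critical percolation (Schramm and Smirnov \cite{SS}), the Brownian web (Ellis and Feldheim \cite{EF}), and the directed landscape (Ganguly, Ginsburg and Himwich \cite{GGH}, following \cite{HP}). Gu and Tsai \cite{GT} showed that the critical stochastic heat flow is black as a noise indexed by time. Ellis and Feldheim asked for black noises of higher dimension. We find them at the critical point of a standard lattice model.

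Throughout, $d\ge3$, the environment is bounded, and $\beta_c<\infty$. Let $M^\beta$ be the random measure on paths defined by the weights, with time divided by $N$ and space by $\sqrt N$.

\begin{theorem}\label{thm:main}
As $\beta\downarrow\beta_c$ the laws of $M^\beta$ are tight. Every limit point has Wiener measure as its mean and is a $(d+1)$-dimensional black noise.
\end{theorem}

As in \cite{SS}, the statement concerns all subsequential limits. We do not prove that they coincide.

The main difficulty is to show that the limits are random at all. A priori the mass could be carried by rare peaks which disappear under scaling, leaving a deterministic heat flow with killing. The next theorem excludes this, and shows that $N$ is the only scale on which randomness is seen. Write $W_n(x)$ for the partition function of paths started at $x$.

\begin{theorem}\label{thm:window}
Let $\varphi\ge0$ be continuous and compactly supported on $\R^d$, with $\int\varphi=1$. Along a sequence on which $\beta\downarrow\beta_c$ and $n\to\infty$, consider
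\[
W_n[\varphi]=2n^{-d/2}\sum_{x\text{ even}}\varphi(x/\sqrt n)\,W_n(x).
\]
\begin{enumerate}[(a)]
\item If $n/N\to0$, then $W_n[\varphi]\to1$ in $L^1$.
\item If $n/N\to t\in(0,\infty)$, then $W_n[\varphi]$ is bounded in $L^q$ for all $q<1+2/d$. Each of its limit points in law has mean $1$ and is not constant.
\item If $n/N\to\infty$, then $W_n[\varphi]\to0$ in probability.
\end{enumerate}
\end{theorem}

Ellis and Feldheim also asked along which boundaries their noise can be cut. Ours can be cut along very rough ones.

\begin{theorem}\label{thm:informal}
In any limit point, the $\sigma$-field of an open subset of $\R^{d+1}$ is unchanged by deleting a closed set of Hausdorff dimension less than $d+1$.
\end{theorem}

The proofs set two facts against each other. First, because the second moment grows exponentially, every fluctuation of the mass is accompanied by an atom, from which the polymer starts afresh. This produces power-law tails. Second, the mass passing through a small box has a bounded truncated moment of order exactly $1+2/d$, since otherwise too many boxes would have a macroscopic effect. The first fact adapts ideas of Junk and Lacoin \cite{JL1,JL2} to a finite time horizon. Together the two give both the randomness and the blackness of the limit.

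Section~\ref{sec:def} defines the model and its limits. Section~\ref{sec:remove} estimates the effect of removing some of the weights. In Section~\ref{sec:length} we identify the correlation length and prove parts (a) and (c) of Theorem~\ref{thm:window}. In Section~\ref{sec:recover} we restate Theorem~\ref{thm:informal} and reduce it to two properties of a perturbed flow. Section~\ref{sec:noise} defines noises formally and completes the proofs. Section~\ref{sec:open} contains open problems.

\section{Definition of the polymer flow}\label{sec:def}

Put $\alpha=1+2/d<2$. Call $x\in\Z^d$ even if its coordinates have even sum, and let $\LL$ be the group of $(n,x)\in\Z\times\Z^d$ with $n$ and $x$ of the same parity. Let $(\omega_z)_{z\in\LL}$ be i.i.d., bounded and not constant, and set
\[
\xi_z=e^{\beta\omega_z}/\E e^{\beta\omega_z},\qquad\sigma^2=\Var\xi_z .
\]
For $\beta$ in a bounded interval there is a constant $L$ with $L^{-1}\le\xi_z\le L$. We write $\E_\Sigma$ for conditional expectation given the weights in $\Sigma\subset\LL$, and $\G_n$ for the $\sigma$-field of the weights up to time $n$.

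Let $S$ be simple random walk, $\bE_{m,x}$ its expectation when $S_m=x$, and $P$ its transition operator. For a finitely supported measure $\mu$ on the even sites define
\[
Z^\mu_0=\mu,\qquad Z^\mu_{n+1}(x)=\xi_{n+1,x}\,(PZ^\mu_n)(x),\qquad W_n^\mu=\sum_xZ^\mu_n(x).
\]
We omit $\mu$ when it is the unit mass at $0$. The process $W^\mu_n$ is a martingale which changes by at most a factor $L$ at each step. If $\mu$ is a probability measure, then $W_n^\mu$ is an average of copies of $W_n$, so it is smaller than $W_n$ in the convex order. The free energy and the moment exponents are
\[
\fe(\beta)=\lim_n\tfrac1n\E\log W_n=\sup_n\tfrac1n\E\log W_n,\qquad
\gamma_\beta(p)=\lim_n\tfrac1n\log\E W_n^p\quad(p\ge1).
\]
Both are continuous in $\beta$, since $\omega$ is bounded. We use three known results.

\begin{enumerate}[(K1)]
\item There is $\beta_c\in(0,\infty]$ such that $\lim W_n>0$ a.s.\ and $\fe(\beta)=0$ for $\beta\le\beta_c$, while $\fe(\beta)<0$ for $\beta>\beta_c$ (\cite{CY}, \cite[Theorem 2.1]{JL1}).
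\item At $\beta=\beta_c$ we have $\sigma^2\sum_{k\ge1}P^{2k}(0)>1$. That is, $\beta_c$ lies strictly above the $L^2$ threshold (\cite{BS,BT}; see \cite[Theorem B]{JL1}).
\item $\gamma_{\beta_c}(p)=0$ for $1\le p\le\alpha$, and $\gamma_{\beta_c}(p)>0$ for $p>\alpha$ (\cite[Corollary 2.2]{JL1}, \cite[Corollary 2.11]{JL2}).
\end{enumerate}
Our assumption $\beta_c<\infty$ holds, for example, when $\omega$ has no atom at its essential supremum \cite{CSY}.

Let $\beta>\beta_c$ and $p>1$. Azuma's inequality for $\log W_n$ shows that $\P(W_n\ge\frac12)$ is exponentially small, while $\E[W_n;W_n\ge\frac12]\ge\frac12$. By H\"older's inequality $\gamma_\beta(p)>0$. Being convex and zero at $1$, the function $\gamma_\beta$ is strictly increasing. We put
\[
N=1/|\fe(\beta)|,\qquad N_p=1/\gamma_\beta(p).
\]
As $\beta\downarrow\beta_c$ we have $N\to\infty$, and $N_p\to\infty$ if $p\le\alpha$. For $p>\alpha$, $N_p$ stays bounded.

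From now on $\beta>\beta_c$ is sufficiently close to $\beta_c$. Positive constants $c,C$ never depend on $\beta$. Unless stated otherwise, they may depend on exponents and test functions that have been fixed. Distances are in the supremum norm, and the lengths $r,\ell$ are sufficiently large integers. We use freely the local limit theorem, and the bound $Ce^{-ca^2/n}$ on the probability that the walk travels distance $a$ within $n$ steps.

Let $\Pi$ be the Polish space of continuous paths $\pi:[s,t]\to\R^d$, $s\le t$. Convergence in $\Pi$ means convergence of $s$ and $t$ and uniform convergence of the paths extended by constants. Let $S^{m,n}\in\Pi$ be the walk between times $m$ and $n$, interpolated linearly and rescaled by $(k,x)\mapsto(k/N,x/\sqrt N)$. Define
\begin{equation}\label{eq:M}
M^\beta=N^{-2}\sum_{m<n}\ 2N^{-d/2}\sum_{x:(m,x)\in\LL}\bE_{m,x}\Big[\prod_{k=m+1}^n\xi_{k,S_k}\ \delta_{S^{m,n}}\Big].
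\end{equation}
Path measures of this kind were attached to the two-dimensional flow by Clark and Mian \cite{CM}.

Let $\Omega$ be the Polish space of measures on $\Pi$ that become finite when multiplied by $e^{-|s|-|t|-|\pi(s)|}$, with the weak topology of these finite measures. By Donsker's theorem $w^\beta=\E M^\beta$ converges in $\Omega$ to a measure $w$. Under $w$, the triple $(s,t,\pi(s))$ has Lebesgue measure on $\{s<t\}$, and $\pi$ is a Brownian motion with covariance $\mathrm{Id}/d$ per unit time. This is the Wiener measure of Theorem~\ref{thm:main}. Since the means converge, the laws of $M^\beta$ are tight.

\begin{definition}
A \emph{polymer flow} is a limit in law $M$ of $M^\beta$ along a sequence $\beta\downarrow\beta_c$. A \emph{test function} is a continuous $F:\Pi\to[0,1]$ on whose support $s$, $t$ and $\pi(s)$ are bounded. It is \emph{carried by} an open set $U\subset\R^{d+1}$ if it vanishes unless the graph of $\pi$ lies in a fixed compact subset of $U$. We let $\F_U$ be the completed $\sigma$-field generated by the variables $M(F)$ with $F$ carried by $U$.
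\end{definition}

Thus $\F_U$ is generated by the restriction of $M$ to paths which stay in $U$, and $\F=\F_{\R^{d+1}}$ is generated by $M$.

\section{Removing part of the disorder}\label{sec:remove}

A \emph{thinned partition function} with initial measure $\mu$ and horizon $n$ is a variable
\[
X=\sum_x\mu(x)\,\bE_{0,x}\Big[F\prod_{z\in\Theta}\xi_z\Big].
\]
Here $F\in[0,1]$ and $\Theta\subset\{(k,S_k):1\le k\le n\}$ are functions of the walk and of auxiliary randomness, which is independent of $\omega$ and is averaged by $\bE$.

\begin{lemma}\label{lem:thin}
Making $\Theta$ smaller decreases $X$ in the convex order. Making $\mu F$ smaller decreases $X-\E X$ in the convex order.
\end{lemma}

\begin{proof}
Fix a site $z$ and all the other weights. Then $X=a+b(\xi_z-1)$ with $b\ge0$. Deleting $z$ from some of the sets $\Theta$ preserves $a$ and decreases $b$. For convex $\Phi$, the function $b\mapsto\E\Phi(a+b(\xi_z-1))$ is convex and minimal at $0$, hence nondecreasing for $b\ge0$. Apply this to the finitely many relevant sites in turn. Up to an additive constant, decreasing $\mu F$ is the same as setting $\Theta=\emptyset$ on the discarded part.
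\end{proof}

A \emph{box of size $r$} is the set of sites in an integer translate of $Q(r)=(0,r^2]\times[-r,r]^d$.

\begin{lemma}\label{lem:remove}
Let $1<q<q'\le2$, and let $X$ be as above. The following hold with $C$ depending only on $d,L,q,q'$ and an upper bound for $\|W_n\|_{q'}$.
\begin{enumerate}[(a)]
\item If $\mu\le b$ pointwise and $\Sigma$ is covered by boxes of sizes $r_j$, then
\[\E|X-\E_{\Sigma^c}X|^q\le Cb^q\sum_jr_j^{dq}.\]
\item If $\Sigma$ consists of all sites with times in $(0,\ell^2]$, then
\[\E|X-\E_{\Sigma^c}X|^q\le C\sum_B\mu(B)^q,\]
where $B$ runs over a tiling of $\Z^d$ by cubes of side $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $\Sigma$ into sets $\Sigma_j$ contained in boxes $Q_j$, of sizes $r_j$ and spatial centers $x_j$. In case (b) use one box of size $\ell$ for each cube. Reveal the weights outside $\Sigma$, then those in $\Sigma_1,\Sigma_2,\dots$, and let $\Delta_j$ be the resulting martingale differences of $X$. The von Bahr--Esseen inequality \cite{vBE} gives $\E|\sum\Delta_j|^q\le2\sum\E|\Delta_j|^q$.

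Now $\Delta_j$ is a conditional expectation of $X-\E_{\Sigma_j^c}X$, to which only walks hitting $Q_j$ contribute. By Lemma~\ref{lem:thin}, $\|\Delta_j\|_q$ is at most twice the norm of the contribution of these walks to $W^\mu_n$. Let $m$ be the initial time of $Q_j$, or $0$ if that time is negative. The contribution equals $\sum_xZ^\mu_m(x)X_x$, where $X_x$ is the partition function of the walks from $(m,x)$ that hit $Q_j$.

The variable $X_x$ is independent of $\G_m$. Its mean is at most $Ce^{-c|x-x_j|^2/r_j^2}$, and $\|X_x\|_{q'}\le\|W_n\|_{q'}$. Interpolating between these bounds gives
\[
\|\Delta_j\|_q\le C\sum_x\|Z^\mu_m(x)\|_q\,e^{-c|x-x_j|^2/r_j^2}.
\]
In case (a), time reversal gives $\|Z_m^\mu(x)\|_q\le bL\|W_n\|_q$. In case (b) we have $m=0$, and Young's convolution inequality on the lattice of cubes finishes the proof.
\end{proof}

\section{The correlation length}\label{sec:length}

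Let $\mu_r$ be the uniform probability measure on the even sites of $[-r,r]^d$. We measure the randomness visible at scale $r$ by
\[
D(r)=\E\big|W^{\mu_r}_{4r^2}-1\big|.
\]

\begin{theorem}\label{thm:length}
\begin{enumerate}[(a)]
\item For each $p\in(1,\alpha)$ we have $cN\le N_p\le CN$.
\item For each $q<\alpha$ and $t>0$, the norms $\|W_n\|_q$, $n\le tN$, are bounded uniformly in $\beta$.
\item For each $\beta$ there is $r$ with $cN\le r^2\le CN$ and $D(r)\ge c$.
\end{enumerate}
\end{theorem}

The proof rests on three lemmas. The first says that $N_p$ is the time it takes to build a tail of exponent $p$.

\begin{lemma}\label{lem:tail}
There are $\alpha_0\in(\alpha,2)$ and $c,C$ such that for all $p\in(1,\alpha_0]$, $n\ge0$, $u\ge1$ and all probability measures $\mu$,
\[
\P\Big(\max_{k\le n}W^\mu_k\ge u\Big)\le Ce^{n/N_p}u^{-p},\qquad
\P\Big(\max_{k\le n}W_k\ge u\Big)\ge cu^{-p}-e^{-n/N_p}.
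\]
The constants do not depend on $p$.
\end{lemma}

In particular, $\|W_n\|_q$ is bounded when $q<p$ and $n/N_p$ is bounded. The second lemma says that if two of these times were far apart, little randomness would be visible between them.

\begin{lemma}\label{lem:decay}
For $1<p'<p<\alpha$ there is $\theta>0$ such that $D(r)\le C(r^2/N_{p'})^\theta$ whenever $N_p\le r^2\le N_{p'}$.
\end{lemma}

The third says that $W_n$ changes only at scales where randomness is visible.

\begin{lemma}\label{lem:incr}
For $q'\in(1,2]$ there is $\theta>0$ such that for all even $\ell\le r$,
\[
\E|W_{4r^2}-W_{r^2}|\le C\big((\ell/r)^\theta+(r/\ell)^dD(r)\big),
\]
where $C$ depends on an upper bound for $\|W_{4r^2}\|_{q'}$.
\end{lemma}

We delay the proofs to Sections~\ref{sec:atoms} and~\ref{sec:scale}, and first draw their main consequence.

\begin{proposition}\label{prop:compare}
If $1<p'<p<\alpha$, then $N_p\le N_{p'}\le CN_p$. Moreover, for each $\beta$ there is $r$ with $cN_p\le r^2\le CN_p$ and $D(r)\ge c$.
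\end{proposition}

\begin{proof}
Fix $p''\in(p,\alpha)$. If $m\le4N_{p''}$ and $n\ge AN_p$, Lemma~\ref{lem:tail} and Doob's inequality give
\[
\E(W_m-u)_+\le Cu^{1-p''},\qquad
\E(W_n-u)_+\ge u\,\P\Big(\max_{k\le n}W_k\ge2u\Big)\ge cu^{1-p}-ue^{-A}.
\]
Fixing first $u$ and then $A\ge4$ large, we get $\E|W_n-W_m|\ge c$. Hence
\begin{equation}\label{eq:sum}
\sum_r\E|W_{4r^2}-W_{r^2}|\ge c,
\end{equation}
where $r$ runs over the powers of two with $N_{p''}\le r^2\le AN_p$.

Suppose that $N_p/N_{p'}\to0$ along a sequence $\beta\downarrow\beta_c$. Lemma~\ref{lem:decay}, for the pair $p',p''$, gives $D(r)\le C(r^2/N_{p'})^\theta$ for all these $r$. Apply Lemma~\ref{lem:incr} with $\ell/r$ comparable to $\max\{r^{-1/2},(r^2/N_{p'})^{\theta/(2d)}\}$. Summing geometric series, we bound the left side of \eqref{eq:sum} by
\[
C\big(N_{p''}^{-\theta'}+(N_p/N_{p'})^{\theta'}\big)
\]
for some $\theta'>0$. This tends to zero, a contradiction.

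So the times $N_p$, $1<p<\alpha$, are pairwise comparable, and \eqref{eq:sum} has a bounded number of terms. One of them is at least $c$. Lemma~\ref{lem:incr}, with $\ell/r$ close to a small constant, gives $D(r)\ge c$ for that term.
\end{proof}

Theorem~\ref{thm:length} thus reduces to comparing $N$ with $N_p$ for a single $p$. This is done in Section~\ref{sec:outside}.

\subsection{Atoms and tails}\label{sec:atoms}

Let $T$ be independent of everything else, with $\P(T\ge n)=e^{-\lambda n}$ for $n\ge0$. Given that $T$ is at least some stopping time, the time remaining is again distributed as $T$. The next lemma is a form, uniform in $\lambda$ and in the initial measure, of the localization theorem of \cite{JL1}. Quadratic functionals like the one in its proof go back to Carmona and Hu \cite{CH}.

\begin{lemma}\label{lem:atom}
There are $\delta_0\in(0,1)$ and $\lambda_0>0$ with the following property. Let $\mu$ be a probability measure, let $0<\lambda\le\lambda_0$, and let $\kappa$ be the first $n\ge0$ with $\max_xZ^\mu_n(x)\ge\delta_0$. Then
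\[
\P\Big(\max_{n\le T}W^\mu_n\ge2\Big)\le2\P(\kappa\le T),\qquad
\E|W_T^\mu-1|\le C\,\P(\kappa\le T)^{1/2}.
\]
\end{lemma}

\begin{proof}
We drop the superscript $\mu$ and write $\|\cdot\|$ for the norm of $\ell^2(\Z^d)$. Independence of the weights gives
\begin{equation}\label{eq:quad}
\begin{aligned}
\E\big[\|P^kZ_{n+1}\|^2\mid\G_n\big]&=\|P^{k+1}Z_n\|^2+\sigma^2P^{2k}(0)\|PZ_n\|^2,\\
\E\big[W_{n+1}^2\mid\G_n\big]&=W_n^2+\sigma^2\|PZ_n\|^2 .
\end{aligned}
\end{equation}
By (K2) there is $\rho<1$ with $\sigma^2\sum_{k\ge1}\rho^kP^{2k}(0)\ge1$ for all $\beta$ near $\beta_c$. Then $V_n=\sum_{k\ge1}\rho^k\|P^kZ_n\|^2$ satisfies
\[
\E[V_{n+1}\mid\G_n]\ge\rho^{-1}V_n,\qquad\rho\|PZ_n\|^2\le V_n\le CW_n\max_xZ_n(x).
\]
Define $\lambda_0$ by $e^{-\lambda_0}=\rho^{1/2}$. We may assume $\kappa>0$. Let $\tau$ be the minimum of $\kappa$ and the first time at which $W_n\ge2$. For $n\le\tau$ we have $V_n\le C\delta_0$. The numbers
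\[
v_n=e^{-\lambda n}\E[V_n;\tau>n],\qquad b_n=e^{-\lambda n}\E[V_n;\tau=n]
\]
are summable and satisfy $v_{n+1}+b_{n+1}\ge\rho^{-1/2}v_n$. Summing over $n$ gives $\sum v_n\le C\sum b_n\le C\delta_0\P(\tau\le T)$. By \eqref{eq:quad},
\[
\E(W_{\tau\wedge T}-1)^2\le C\sum_nv_n\le\tfrac12\P(\tau\le T)
\]
if $\delta_0$ is small enough. On $\{\tau\le T<\kappa\}$ we have $W_\tau-1\ge1$. Therefore $\P(\tau\le T)\le2\P(\kappa\le T)$, which gives the first claim. The second follows because $\E|W_T-W_{\tau\wedge T}|\le2\E[W_\tau;\tau\le T]\le4L\,\P(\tau\le T)$.
\end{proof}

The argument for the tails parallels those of \cite{J1,JL2} for an infinite horizon.

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
By (K3) and continuity there is $\alpha_0\in(\alpha,2)$ with $\gamma_\beta(\alpha_0)\le\lambda_0$ for all $\beta$ near $\beta_c$. Take $\lambda=1/N_p$, and put $a^\mu(u)=\P(\max_{n\le T}W^\mu_n\ge u)$. Let $\tau_u$ be the first time at which $W_n\ge u$, so that $W_{\tau_u}\le Lu$ for $u\ge1$. Doob's inequality and the convex order give
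\begin{equation}\label{eq:anymu}
a^\mu(2u)\le\E(W^\mu_T/u-1)_+\le\E(W_T/u-1)_+\le u^{-1}\E[W_{\tau_u};\tau_u\le T]\le La(u).
\end{equation}
Restarting the polymer at $\tau_u$, we deduce that $a(2Luv)\le La(u)a(v)$ for $u,v\ge1$.

To reach $2Lu$ the mass must double after $\tau_u$. So by Lemma~\ref{lem:atom}, an atom of mass at least $\delta_0u$ appears by time $T$ with probability at least $a(2Lu)/2$. Keeping only the paths through the first such atom, we get $a(\delta_0uv)\ge\frac12a(2Lu)a(v)$.

Thus $La(u/(2L))$ is submultiplicative on $u\ge2L$, and $\frac12a(2Lu/\delta_0)$ is positive and supermultiplicative on $u\ge1$. By Fekete's lemma, $\tilde p=-\lim_{u\to\infty}\log a(u)/\log u$ exists, is finite, and on these respective ranges
\[
u^{-\tilde p}\le La(u/(2L)),\qquad\tfrac12a(2Lu/\delta_0)\le u^{-\tilde p}.
\]
By the choice of $\lambda$, the moment $\E W_T^q$ is finite for $1<q<p$ and infinite for $q>p$. By Doob's inequality the same is true of $\E\max_{n\le T}W_n^q$. Hence $\tilde p=p$.

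Since $p<2$, we obtain $a(u)\ge cu^{-p}$ and, by \eqref{eq:anymu}, $a^\mu(u)\le Cu^{-p}$, with constants independent of $p$. The lemma follows from $\P(T\ge n)=e^{-n/N_p}$.
\end{proof}

\subsection{The mass passing through a box}

Start a walk from every even site, retain the walks that hit $Q(r)$, and use only the weights in $Q(r)$. This gives the variables
\[
Y_r=r^{-d}\sum_{x\text{ even}}\bE_{0,x}\Big[\one_{\{S\text{ hits }Q(r)\}}\prod_{(k,S_k)\in Q(r)}\xi_{k,S_k}\Big],\qquad
Y^*_r=\max_{k\ge0}\E[Y_r\mid\G_k].
\]
Note that $c\le\E Y_r\le C$. The next lemma turns a moment of any order $q>1$ into a moment of the critical order $\alpha$. That $\alpha$ arises from counting space-time boxes was seen by Junk \cite{J2}. For us it is essential that the count loses not even a logarithm.

\begin{lemma}\label{lem:critical}
For $1<q\le2$ and all integers $K\ge1$,
\[
\E\big[(Y^*_r\wedge K^{d/2})^\alpha\big]\le C\,\|W_{3Kr^2}\|_q^2 .
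\]
\end{lemma}

\begin{proof}
Write $W=W_{3Kr^2}$. We first show that for any independent $\sigma$-fields $\HH_1,\dots,\HH_k$,
\begin{equation}\label{eq:count}
\sum_i\P\big(\E[W\mid\HH_i]\ge2\big)\le C\|W\|_q^2 .
\end{equation}
This comes from the $L^q$-boundedness of the first Hoeffding projection (see Bourgain \cite{B}), whose proof we recall. Let $\Delta_i$ be the martingale differences of $W$ along $\HH_1\vee\dots\vee\HH_i$. Then $X_i=\E[W\mid\HH_i]-1$ equals $\E[\Delta_i\mid\HH_i\vee\dots\vee\HH_k]$. These last $\sigma$-fields are monotone in $i$, so Stein's inequality \cite{St} and then Burkholder's give
\[
\Big\|\Big(\sum X_i^2\Big)^{1/2}\Big\|_q\le C\Big\|\Big(\sum\Delta_i^2\Big)^{1/2}\Big\|_q\le C\|W\|_q .
\]
The $X_i$ are independent. If the sum $s$ in \eqref{eq:count} is at least $8$, Chebyshev's inequality shows that with probability at least $\frac12$ at least $s/2$ of them are $\ge1$. As $\|W\|_q\ge1$, this proves \eqref{eq:count}.

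For $1\le j\le K$ and $y\in\Z^d$ with $|y|\le\sqrt j$, consider the box $Q=Q(r)+(2jr^2,4ry)$. These boxes are disjoint. Let $Y_Q$ be the corresponding translate of $Y_r$, and let $Y'_Q$ be the part of it coming from starting points with $|x-4ry|>2r\sqrt j$. Then $\E Y'_Q\le Ce^{-cj}$. The other starting points satisfy $P^{2jr^2}(x)\ge c_0j^{-d/2}r^{-d}$, so
\[
\E_QW\ge c_0j^{-d/2}(Y_Q-Y'_Q).
\]
Put $C_0=1+2/c_0$. Let $\HH_Q$ be the $\sigma$-field of the weights in $Q$, stopped when $\E[Y_Q\mid\G_k]$ first reaches $C_0j^{d/2}$. If this level is reached and $\E[Y'_Q\mid\HH_Q]\le1$, then $\E[W\mid\HH_Q]\ge2$. Hence \eqref{eq:count} gives
\[
\sum_{j=1}^Kj^{d/2}\Big(\P(Y^*_r\ge C_0j^{d/2})-Ce^{-cj}\Big)\le C\|W\|_q^2 .
\]
The integral of $u^{\alpha-1}$ between $C_0j^{d/2}$ and $C_0(j+1)^{d/2}$ is at most $Cj^{d/2}$, and the lemma follows.
\end{proof}

In the other direction, visible randomness forces a heavy tail. A superscript $[R]$ will mean that only paths staying in $[-R,R]^d$ are counted. Directly from the definitions, for every integer $A\ge2$,
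\begin{equation}\label{eq:YW}
Y^*_{2Ar}\ge cA^{-d}\max_{k\le2Ar^2}W_k^{\mu_r,[2Ar]}.
\end{equation}

\begin{lemma}\label{lem:regrow}
For all integers $A\ge2$, all $v\ge1$ and $p\in(1,\alpha_0]$,
\begin{align}
\P\Big(\max_{k\le2Ar^2}W_k^{\mu_r,[2Ar]}\ge\frac{\delta_0v}2\Big)&\ge\big(cD(r)^2-Ce^{-cA}\big)\,\P\Big(\max_{k\le Ar^2}W_k^{[Ar]}\ge v\Big),\label{eq:regrow}\\
\P\Big(\max_{k\le Ar^2}W_k^{[Ar]}\ge v\Big)&\ge cv^{-p}-e^{-Ar^2/N_p}-Ce^{-cA}.\label{eq:confined}
\end{align}
\end{lemma}

\begin{proof}
Start from $\mu_r$ or from $0$. The mass of the paths that have left $[-Ar,Ar]^d$ is a nonnegative submartingale, with mean at most $Ce^{-cA}$ at time $Ar^2$. Outside an event of probability $Ce^{-cA}$ it therefore stays below $\delta_0/2$ until that time. Together with Lemma~\ref{lem:tail} at level $2v$, this gives \eqref{eq:confined}.

Now apply Lemma~\ref{lem:atom} to $\mu_r$ with $\lambda=r^{-2}$. Since $|W^{\mu_r}_k-1|$ is a submartingale, $D(r)\le e^4\,\E|W_T^{\mu_r}-1|$. Hence $\P(\kappa\le Ar^2)\ge cD(r)^2-e^{-A}$. So with probability at least $cD(r)^2-Ce^{-cA}$, the paths confined to $[-Ar,Ar]^d$ create an atom of mass at least $\delta_0/2$ by time $Ar^2$. Restarting from the first such atom gives \eqref{eq:regrow}.
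\end{proof}

\subsection{Proofs of the two scale lemmas}\label{sec:scale}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Put $K=N_{p'}/r^2$. As $D(r)\le2$, we may assume that $K$ is large. Take $v=K^{d/2}$ and $A=\lceil K^\eta\rceil$, where $\eta=(\alpha-p)/(4\alpha)$. Since $r^2\ge N_p$, the right side of \eqref{eq:confined} is at least $cK^{-dp/2}$. By \eqref{eq:YW} and \eqref{eq:regrow},
\[
\P\big(Y^*_{2Ar}\ge c(K/A^2)^{d/2}\big)\ge\big(cD(r)^2-Ce^{-cA}\big)K^{-dp/2}.
\]
Apply Lemma~\ref{lem:critical} with $2Ar$, $\lceil K/A^2\rceil$ and some $q<p'$. The time that appears there is at most $24N_{p'}$, so the norm is bounded. Hence the left side above is at most $C(K/A^2)^{-d\alpha/2}$. We obtain $D(r)^2\le CK^{-d(\alpha-p)/4}+Ce^{-cA}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:incr}]
We find a time at which the polymer is spread out, and then smooth it by removing the weights for a short while.

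Let $g=\sum_{k\ge\ell^2}P^{2k}(0)\le C\ell^{2-d}$. By \eqref{eq:quad},
\[
gW_n^2-\sum_{k\ge\ell^2}\|P^kZ_n\|^2-\sum_{m<n}\|P^{\ell^2}Z_m\|^2
\]
is a martingale started at $0$. Stop it at $\tau_u$, where $u=r/\ell$. Since $\E W^2_{n\wedge\tau_u}\le Lu$, we get
\[
\sum_{m\ge0}\E\big[\|P^{\ell^2}Z_m\|^2;m<\tau_u\big]\le Cu\ell^{2-d}.
\]
The local limit theorem gives $\|P^{\ell^2}Z_m\|^2\ge c\ell^{-d}\sum_BZ_m(B)^2$, with cubes $B$ of side $\ell$. So there is a deterministic $m<r^2$ such that
\begin{equation}\label{eq:spread}
\E\Big[\sum_BZ_m(B)^2;m<\tau_u\Big]\le C\ell/r .
\end{equation}

Let $W'$ be $W=W_{4r^2}$ with the weights at times in $(m,m+\ell^2]$ replaced by $1$. Fix $q\in(1,q')$. Lemma~\ref{lem:remove}(b), applied given $\G_m$, yields
\[
\E\big[|W-W'|^q;m<\tau_u\big]\le C\,\E\Big[\sum_BZ_m(B)^q;m<\tau_u\Big]\le C(\ell/r)^{q-1}.
\]
The last step is H\"older's inequality between $\E W_m=1$ and \eqref{eq:spread}. Also $\P(\tau_u\le m)\le1/u$, so
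\[
\E\big[|W-W'|;\tau_u\le m\big]\le2\E[W_m;\tau_u\le m]\le C(\ell/r)^{1-1/q}.
\]
Thus $\E|W-W'|\le C(\ell/r)^\theta$ with $\theta=1-1/q$.

Let $\nu$ be the law of the walk after $\ell^2$ steps. Then $W'-W_m$ is a combination, with coefficients $Z_m(x)$, of copies of $W^\nu_{4r^2-m-\ell^2}-1$ that are independent of $\G_m$. On $[-r,r]^d$ we have $\nu\le C(r/\ell)^d\mu_r$, and the remaining mass of $\nu$ is at most $C(\ell/r)^2$. By Lemma~\ref{lem:thin},
\[
\E|W'-W_m|\le C(r/\ell)^dD(r)+C(\ell/r)^2 .
\]
Finally, $\E|W-W_{r^2}|\le2\E|W-W_m|$ by the martingale property.
\end{proof}

\subsection{Times far from the correlation length}\label{sec:outside}

The proof of the next lemma is a coarse-grained version of the change of measure in \cite{JL1}.

\begin{lemma}\label{lem:extinct}
Let $p=1+1/(2d+4)$. Then $\E(W_n^\mu)^{1/2}\to0$ as $n/N_p\to\infty$, uniformly in $\beta$ and in the probability measures $\mu$ supported in $\{|x|\le\sqrt n\}$.
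\end{lemma}

\begin{proof}
Take $r$ from Proposition~\ref{prop:compare}. Put $K=n/r^2$, $u=K^{d+2}$, $A=\lceil K^{1/4}\rceil$ and $s=2Ar^2$. Let $E$ be the event $\{\max_{k\le s}W^{\mu_r}_k\ge u\}$. Then $\P(E)\le1/u$. For large $K$, Lemma~\ref{lem:regrow} gives $\P(E)\ge cu^{-p}$, and so
\[
\E[W_s^{\mu_r};E]\ge u\P(E)\ge cK^{-1/2}.
\]
Let $t_j=j(s+2r^2)-s$ for $1\le j\le n/(s+2r^2)$. The number of these times is of order $K^{3/4}$. Let $G$ be the union of the translates of $E$ by the vectors $(t_j,2ry)$, with $y\in\Z^d$, $|y|\le K$. Then $\P(G)\le CK^{d+1}/u\to0$.

The probability measure $W_n^\mu\,\P$ can be sampled by running a walk $S$ from $\mu$ and size-biasing the weights it visits. Condition on the walk and the weights up to time $t_j-2r^2$, and let $2ry_j$ be a point of $2r\Z^d$ nearest to the walk at that time. The conditional law of $S_{t_j}$ dominates $c\mu_r(\cdot-2ry_j)$. So the translate of $E$ by $(t_j,2ry_j)$ has conditional probability at least $c\,\E[W_s^{\mu_r};E]\ge cK^{-1/2}$, and it is decided by time $t_{j+1}-2r^2$. With probability tending to one, one of these events occurs and all $|y_j|$ are at most $K$. Thus $\E[W_n^\mu;G^c]\to0$. To finish, use
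\[
\E(W_n^\mu)^{1/2}\le\P(G)^{1/2}+\E[W^\mu_n;G^c]^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
Take $p$ as in Lemma~\ref{lem:extinct}. It remains to show that $c/N_p\le|\fe(\beta)|\le C/N_p$.

The first inequality follows by the usual fractional moment argument (see \cite{BCT} for its use in $d=2$). Let $n$ be an even integer close to $KN_p$, and tile $\Z^d$ by cubes $B$ of side $\lfloor\sqrt n\rfloor$. If $\mu$ is a probability measure on one cube $B_0$, then $\E Z^\mu_n(B)^{1/2}$ is bounded both by $\E(W^\mu_n)^{1/2}$ and by $Ce^{-c\operatorname{dist}(B,B_0)^2/n}$. For a large constant $K$, Lemma~\ref{lem:extinct} therefore gives $\sum_B\E Z_n^\mu(B)^{1/2}\le\frac12$. Decompose $W_{kn}$ according to the cubes visited at times $n,2n,\dots,kn$. Subadditivity of the square root gives $\E W_{kn}^{1/2}\le2^{-k}$, and so $\fe(\beta)\le-c/N_p$.

For the second inequality we use a stopping argument as in \cite{J1}. Let $n=\lceil N_p\rceil$ and $q\in(1,p)$. For a probability measure $\mu$, let $\tau$ be the first time at which $W^\mu_k\le\frac12$. Then
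\[
1=\E W^\mu_{\tau\wedge n}\le\tfrac12+\|W_n\|_q\,\P(\tau>n)^{1-1/q},
\]
so $\P(\tau\le n)\le1-c$. Iterating, $\P(W_n\le(2L)^{-j})\le(1-c)^j$. Hence $\E\log W_n\ge-C$ and $\fe(\beta)\ge-C/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}(a) and (c)]
Part (c) follows from Lemma~\ref{lem:extinct} on covering the support of $\varphi$ by finitely many unit cubes.

For (a), Lemma~\ref{lem:thin} bounds $\E|W_n[\varphi]-\E W_n[\varphi]|$ by $CD(r)$, with $r$ of order $\sqrt n$. So suppose that $D(r)\ge c$ along a sequence with $r\to\infty$ and $r^2/N\to0$. Fix $A$ so that the first factor on the right of \eqref{eq:regrow} is bounded below.

Given $J>1$, choose $p\in(\alpha,\alpha_0]$ with $J^{p-\alpha}\le2$. Since $N_p$ stays bounded, Lemma~\ref{lem:tail} provides a fixed $n_0$ such that $\P(\max_{k\le n_0}W_k\ge v)\ge cv^{-\alpha}$ for $1\le v\le J$. Once $r\ge n_0$, confinement to $[-Ar,Ar]^d$ is no restriction up to time $n_0$. Then \eqref{eq:YW} and \eqref{eq:regrow} give $\P(Y^*_{2Ar}\ge cv)\ge cv^{-\alpha}$ for $1\le v\le J$. Hence
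\[
\E\big[(Y^*_{2Ar}\wedge J)^\alpha\big]\ge c\log J,
\]
with $c$ independent of $J$. By Lemma~\ref{lem:critical} and Theorem~\ref{thm:length}(b), the left side is eventually bounded by a constant independent of $J$. This is a contradiction for large $J$.
\end{proof}

\section{Recovering the flow from subdomains}\label{sec:recover}

Fix a polymer flow $M$. From now on, limits in $\beta$ are taken along the sequence that defines it. By Theorem~\ref{thm:length}(b), $M^\beta(F)$ is bounded in $L^q$ for each test function $F$ and each $q<\alpha$. In particular $\E M=w$. We can now restate Theorem~\ref{thm:informal}.

\begin{theorem}\label{thm:recover}
If $U\subset\R^{d+1}$ is open and $H$ is closed with Hausdorff dimension less than $d+1$, then $\F_U=\F_{U\setminus H}$.
\end{theorem}

Let $F$ be a test function which vanishes unless the graph of the path lies in a compact set $\Lambda\subset U$. We must show that $M(F)$ is $\F_{U\setminus H}$-measurable. A path may cross $H$ infinitely often, so we cannot simply concatenate its excursions. For the Brownian web, Ellis and Feldheim \cite{EF} met this obstacle by letting the path ignore the web near the cut. We borrow their idea, and let the path ignore the weights near $H$. It will also ignore them in short time gaps, which makes concatenation a continuous operation.

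\subsection{The perturbed flow}

Fix $q<\alpha$ with $dq-1>\max(d,\dim H)$, which is possible since $d\alpha-1=d+1$. Given $\zeta>0$, cover $H\cap\Lambda$ by finitely many open cubes of sides $\eps_j<1$ with $\sum\eps_j^{dq-1}<\zeta$. Choose $\eps>0$ so that $\operatorname{dist}(\Lambda,U^c)>2\eps$, and so that these cubes contain every point of $\Lambda$ within $3\eps$ of $H$. Let $\chi:\Pi\to[0,1]$ be continuous, equal to $0$ if the graph is within $\eps$ of $H\cup U^c$, and equal to $1$ if it is at distance at least $2\eps$ from that set.

Take $0<5\delta<\eta<\eps$. For $i\in\Z$ fix continuous probability densities supported in $[i\eta+\delta,i\eta+2\delta]$ and in $[(i+1)\eta-2\delta,(i+1)\eta-\delta]$. Sample independent times $a_i,b_i\in N^{-1}\Z$ with probabilities proportional to these two densities. For a path $\pi$ on $[s,t]$, let $I(\pi)$ be the set of $i$ with $[i\eta,(i+1)\eta]\subset[s,t]$. For $i\in I(\pi)$, let $\pi_i$ be the restriction of $\pi$ to $[a_i,b_i]$, and let $\xi(\pi_i)$ be the product of the weights it visits during $(a_i,b_i]$.

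\begin{definition}
The \emph{perturbed flow} $\widetilde M^\beta$ is obtained from \eqref{eq:M} by replacing the product of the weights along $\pi=S^{m,n}$ with
\[
\prod_{i\in I(\pi)}\big(\chi(\pi_i)\xi(\pi_i)+1-\chi(\pi_i)\big)
\]
and averaging over the times $a_i,b_i$.
\end{definition}

In other words, the piece $\pi_i$ keeps its weights with probability $\chi(\pi_i)$, and all other weights are discarded. Theorem~\ref{thm:recover} reduces to the following two lemmas.

\begin{lemma}\label{lem:close}
The parameters can be chosen to make $\limsup_\beta\E|M^\beta(F)-\widetilde M^\beta(F)|$ arbitrarily small.
\end{lemma}

\begin{lemma}\label{lem:glue}
For fixed parameters, $(M^\beta,\widetilde M^\beta(F))$ converges in law to $(M,\Psi)$, where $\Psi$ is $\F_{U\setminus H}$-measurable.
\end{lemma}

\begin{proof}[Proof of reduction]
By Fatou's lemma, $\E|M(F)-\Psi|$ can be made arbitrarily small. So $M(F)$ is an $L^1$ limit of $\F_{U\setminus H}$-measurable variables.
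\end{proof}

\subsection{Convergence of the perturbed flow}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
Call a path good if it oscillates by less than $\eps$ on each time interval of length $\eta$. The other paths contribute at most $2w^\beta(F;\text{not good})$ to the expectation. By Donsker's theorem, the upper limit of this in $\beta$ tends to $0$ with $\eta$.

Only $O(N^2)$ pairs $(m,n)$ contribute to \eqref{eq:M}. Fix one. After a translation, the contributions of the good paths to the inner sums are thinned partition functions $X$ and $\widetilde X$, with initial measure at most $2N^{-d/2}$ and horizon at most $CN$. Let $\Sigma$ consist of the sites whose rescaled position lies in $\Lambda$ and is
\begin{itemize}
\item in one of the covering cubes, or
\item within time $\eta$ of $m/N$ or of $n/N$, or
\item within time $2\delta$ of $\eta\Z$.
\end{itemize}
If $\pi$ is good, $F(\pi)>0$ and $\chi(\pi_i)<1$, then all of $\pi_i$ is within $3\eps$ of $H$. So every discarded weight lies in $\Sigma$, and $\E_{\Sigma^c}X=\E_{\Sigma^c}\widetilde X$.

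For large $N$, a rescaled cube of side $h<1$ is covered by $C/h$ boxes of size $\lceil h\sqrt N\rceil$. It therefore contributes $Ch^{dq-1}$ to the bound of Lemma~\ref{lem:remove}(a). A time slab of thickness $h$ in $\Lambda$ is covered by $Ch^{-d}$ such cubes. Applying that lemma to both $X$ and $\widetilde X$, with $q'\in(q,\alpha)$, we get
\[
\E|X-\widetilde X|^q\le C\big(\zeta+\eta^{dq-d-1}+\eta^{-1}\delta^{dq-d-1}\big).
\]
Now choose $\zeta$, then $\eta$, then $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Let $h_i(\pi)$ be the product of the two densities used for $a_i$ and $b_i$, evaluated at the initial and final times of $\pi$, multiplied by a continuous cutoff. The cutoff equals $1$ if the graph lies in $\Lambda$, and vanishes unless it lies in a fixed bounded set. Put
\[
\nu_i^\beta=h_i\cdot\big(\chi M^\beta+(1-\chi)w^\beta\big).
\]
The Markov property of the walk, and its reversibility for counting measure, give
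\[
\widetilde M^\beta(F)=\sum_I\int K_I^\beta\big((\pi_i)_{i\in I}\big)\prod_{i\in I}\nu_i^\beta(d\pi_i),
\]
where $I$ runs over the finitely many possible values of $I(\pi)$. The term $I=\emptyset$ is the convergent constant $w^\beta(F;I(\pi)=\emptyset)$.

For $I\ne\emptyset$ the kernel $K^\beta_I$ is deterministic, and is obtained as follows. Join consecutive pieces by independent random walk bridges. Extend the first piece backward to time $m/N$, and the last forward to time $n/N$, by free walks. Take the expectation of $F$, and for each bridge multiply by $\frac12N^{d/2}$ times its transition probability. Then sum, with a factor $N^{-2}$, over the pairs $(m,n)$ that give the index set $I$. A last factor, which tends to $1$, normalizes the laws of the $a_i$ and $b_i$.

Every bridge lasts for a rescaled time at least $2\delta$, so the kernels are uniformly bounded. Let $K_I$ be the continuous kernel defined in the same way from Brownian motion. By the local limit theorem and the invariance principles for walks and bridges, $K_I^\beta((\pi_i^\beta))\to K_I((\pi_i))$ whenever lattice pieces $\pi_i^\beta$ converge to $\pi_i$.

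Use Skorokhod's representation to make $M^\beta\to M$ almost surely. The finite measures $\nu_i^\beta$ then converge weakly to $\nu_i=h_i\cdot(\chi M+(1-\chi)w)$, and their products converge as well. Therefore $\widetilde M^\beta(F)$, which is a function of $M^\beta$, converges to $\Psi=\sum_I\int K_I\prod d\nu_i$. Since $h_i\chi$ is carried by $U\setminus H$, the variable $\Psi$ is $\F_{U\setminus H}$-measurable.
\end{proof}

\section{Conclusions about the noise}\label{sec:noise}

We now make the statement of Theorem~\ref{thm:main} precise, following \cite{EF,T04,T14}. A \emph{$(d+1)$-dimensional noise} is a probability space $(\Omega,\F,\P)$ with sub-$\sigma$-fields $\F_R$, indexed by the open and possibly infinite rectangles of $\R^{d+1}$, and with a measurable, measure-preserving action $(T_h)$ of $\R^{d+1}$, such that:
\begin{enumerate}[(a)]
\item if a coordinate hyperplane cuts $R''$ into $R$ and $R'$, then $\F_R$ and $\F_{R'}$ are independent and generate $\F_{R''}$;
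\item $T_h$ carries $\F_R$ to $\F_{R+h}$;
\item the $\F_R$ together generate $\F$.
\end{enumerate}
A variable $X\in L^2$ is \emph{linear} if $X=\sum_R\E[X\mid\F_R]$ for every partition of $\R^{d+1}$ by finitely many coordinate hyperplanes. The noise is \emph{black} if $\F$ is nontrivial and $0$ is the only linear variable.

\begin{proposition}\label{prop:noise}
Every polymer flow is a $(d+1)$-dimensional noise, and $\F$ is nontrivial.
\end{proposition}

\begin{proof}
Translations act continuously on $\Omega$. The law of $M^\beta$ is invariant under the rescaled group $\LL$, so the law of $M$ is invariant under all translations. Properties (b) and (c) are clear.

If test functions are carried by disjoint open sets, their integrals against $M^\beta$ depend on disjoint sets of weights. This independence passes to the limit. Graphs of paths are connected, so $\F_{R\cup R'}=\F_R\vee\F_{R'}$. Theorem~\ref{thm:recover}, with $H$ the hyperplane, now gives (a).

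Take $r$ from Theorem~\ref{thm:length}(c), so that $4r^2\le t_0N$ for a constant $t_0$. Let $F\ne0$ be a test function of $(s,t,\pi(s))$ alone, supported in $\{s\le-1,\ t\ge t_0\}$. The conditional expectation of $M^\beta(F)$ given the weights at times in $(0,4r^2]$ is $W^\nu_{4r^2}$ for a deterministic $\nu$. The local limit theorem gives $\nu\ge c\mu_r$. By Lemma~\ref{lem:thin},
\[
\E|M^\beta(F)-\E M^\beta(F)|\ge cD(r)\ge c.
\]
By uniform integrability, $M(F)$ is not constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}(b)]
The moment bound, and with it the value of the mean, follow from Theorem~\ref{thm:length}(b). Suppose that $W_n[\varphi]\to1$ in law, hence in $L^1$, along a subsequence. Pass to a further subsequence that defines a polymer flow $M$.

Choose an open cube $B$ with $\varphi(\cdot/\sqrt t)>0$ on its closure, and let $F$ be carried by $R=(0,t/2)\times B$. After a translation by $(-m,0)$ or $(-m,e_1)$, each inner sum of \eqref{eq:M} for $M^\beta(F)$ is obtained from $CW_n[\varphi]$ by the operations of Lemma~\ref{lem:thin}. Hence $M(F)$ is constant, and $\F_R$ is trivial. Translates of $R$ tile space, so properties (a) and (b) make the $\sigma$-field of every bounded rectangle trivial. These generate $\F$, contradicting Proposition~\ref{prop:noise}.
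\end{proof}

It remains to prove blackness. The key point is that a macroscopic amount of mass is never created inside a single small box. Let $\psi(y)=y^2$ for $0\le y\le1$ and $\psi(y)=2y-1$ for $y\ge1$. This function is convex and increasing.

\begin{lemma}\label{lem:source}
With $r=\lceil\eps\sqrt N\rceil$, we have $\displaystyle\lim_{\eps\to0}\limsup_{\beta}\ \eps^{-(d+2)}\,\E\psi(\eps^dY_r)=0$.
\end{lemma}

\begin{proof}
Write $Y=Y_r$, $Y^*=Y^*_r$ and $u_0=\eps^{-d}$, so that $u_0^\alpha=\eps^{-(d+2)}$. Lemma~\ref{lem:critical} with $K=\lceil\eps^{-2}\rceil$, together with Theorem~\ref{thm:length}(b), gives
\begin{equation}\label{eq:crit}
\E\big[(Y^*\wedge u_0)^\alpha\big]\le C,
\end{equation}
with $C$ independent of $\eps$. We claim that for fixed $h\in(0,1]$ and $u=hu_0$,
\begin{equation}\label{eq:small}
\lim_{\eps\to0}\limsup_\beta\ u^\alpha\,\P(Y^*\ge u)=0 .
\end{equation}

Given $J>1$, choose $p\in[1+1/d,\alpha)$ with $J^{\alpha-p}\le2$. Take $\eps$ so small that $u\ge J^\alpha$, $u/J\ge\E Y$ and $r^2\le N_p$. The last is possible by Theorem~\ref{thm:length}(a). For $v\in[u/J,u]$, let $\tau$ be the first time at which $\E[Y\mid\G_k]\ge v$. On $\{\tau<\infty\}$ split $Y=Y'+Y''$, according to whether or not the walk has hit $Q(r)$ by time $\tau$.

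The walks counted in $Y''$ have collected no weights by time $\tau$, so $\E[Y''\mid\G_\tau]\le C$. Given $\G_\tau$, the martingale of $Y''$ thus reaches $u/2$ with probability at most $C/u\le C(v/u)^\alpha$.

Given $\G_\tau$, the variable $Y'$ is a thinned partition function with $F=1$, initial mass at most $Lv$, and horizon at most $N_p$. By Doob's inequality and Lemmas~\ref{lem:thin} and~\ref{lem:tail}, its martingale reaches $u/2$ with probability at most
\[
\frac4u\,\E\Big(LvW_{r^2}-\frac u4\Big)_+\le C(v/u)^p\le2C(v/u)^\alpha .
\]

Hence $u^\alpha\P(Y^*\ge u)\le Cv^\alpha\P(Y^*\ge v)$, with $C$ independent of $J$. Integrate against $dv/v$ over $[u/J,u]$ and use \eqref{eq:crit}. This gives $u^\alpha\P(Y^*\ge u)\le C/\log J$, which proves \eqref{eq:small}.

Finally,
\[
\psi(y)\le h^{2-\alpha}(y\wedge1)^\alpha+\one_{\{y\ge h\}}+2y\one_{\{y\ge1\}},
\]
and optional stopping gives $\E[Y;Y\ge u_0]\le Lu_0\P(Y^*\ge u_0)$. By \eqref{eq:crit} and \eqref{eq:small}, the upper limit in the lemma is at most $Ch^{2-\alpha}$. Let $h\to0$.
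\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Tightness and the value of the mean have been shown, and Proposition~\ref{prop:noise} gives a nontrivial noise. For blackness we verify a variance criterion of the kind used by Tsirelson \cite[Section 7a]{T04}.

Let $f=\Phi(M(F_1),\dots,M(F_k))$, where $\Phi$ is bounded and Lipschitz and the test functions $F_j$ are carried by a bounded rectangle $R$. Such variables are dense in $L^2$. Let $f^\beta$ be the same function of $M^\beta$.

Let $Q$ be a translate of $(0,\eps^2)\times(0,\eps)^d$. For $\beta$ close to $\beta_c$, the sites that rescale into $Q$ lie in a translate $Q'$ of $Q(r)$ by an element of $\LL$, where $r=\lceil2\eps\sqrt N\rceil$. Let $f_0^\beta$ be $f^\beta$ with the weights in $Q'$ replaced by $1$. This change affects only the paths that hit $Q'$. Bound the change in the weight of such a path by the sum of its old and new weights, and average over the weights outside $Q'$. Counting measure is stationary for the walk, so the pair $(m,n)$ in \eqref{eq:M} contributes at most
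\[
N^{-2}\cdot2N^{-d/2}r^d\big(\E_{Q'_{m,n}}Y_{Q'}+\E Y_{Q'}\big).
\]
Here $Y_{Q'}$ is the translate of $Y_r$, and $Q'_{m,n}$ is the part of $Q'$ with times in $(m,n]$. Let $\overline Y$ be the average of $\E_{Q'_{m,n}}Y_{Q'}$ over the $O(N^2)$ relevant pairs. Since $f_0^\beta$ is independent of the weights in $Q'$,
\[
|\E_{Q'}f^\beta-\E f_0^\beta|\le C\min\{1,\eps^d(\overline Y+1)\}.
\]
Using $(y\wedge1)^2\le\psi(y)$ and Jensen's inequality, we obtain
\[
\Var(\E_{Q'}f^\beta)\le C\eps^{2d}+C\,\E\psi(\eps^dY_r).
\]

Let $g$ be a bounded continuous function of finitely many variables $M(F)$ with $F$ carried by $Q$. Its lattice version $g^\beta$ depends only on the weights in $Q'$, so
\[
\operatorname{Cov}(f,g)^2=\lim_\beta\operatorname{Cov}(f^\beta,g^\beta)^2\le\Var(g)\,\limsup_\beta\Var(\E_{Q'}f^\beta).
\]
Such $g$ are dense in $L^2(\F_Q)$. As $2d>d+2$, Lemma~\ref{lem:source} gives
\[
\Var\big(\E[f\mid\F_Q]\big)=o(\eps^{d+2})\quad\text{uniformly in }Q.
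\]

Now let $X$ be linear. Then $\E X=0$. Take a partition by finitely many coordinate hyperplanes in which $R$ is covered by $O(\eps^{-(d+2)})$ rectangles $Q$ as above. The $\sigma$-fields of the other cells are independent of $f$, and the variables $\E[X\mid\F_Q]$ are orthogonal. By the Cauchy--Schwarz inequality,
\[
|\E[fX]|\le\|X\|_2\Big(\sum_Q\Var\big(\E[f\mid\F_Q]\big)\Big)^{1/2}\longrightarrow0\quad\text{as }\eps\to0 .
\]
So $X$ is orthogonal to a dense set, and $X=0$.
\end{proof}

\section{Remarks and open problems}\label{sec:open}

For $d=2$, Berger and Nakajima \cite{BN} show that the growth rate of the second moment gives the order of the free energy. By Theorem~\ref{thm:length}, for $d\ge3$ this role is played by every moment of order in $(1,1+2/d)$. In the planar case the scaling limit is moreover unique \cite{CSZ}. Our estimates hold only up to constants, and they leave the corresponding question open.

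\begin{openproblem}
Does $M^\beta$ converge as $\beta\downarrow\beta_c$? Is the limit independent of the law of $\omega$?
\end{openproblem}

Boundedness of the environment was used mainly to control the martingales when they cross a level. The overshoot estimates of \cite{JL2} may allow it to be dropped.

\begin{openproblem}
Extend Theorem~\ref{thm:main} to Gaussian environments, and to the mollified stochastic heat equation in $d\ge3$.
\end{openproblem}

Theorem~\ref{thm:recover} shows that any boundary across which the noise fails to factorize has full Hausdorff dimension. So, as Ellis and Feldheim expected for the Brownian web, dimension alone is unlikely to describe the admissible domains.

\begin{openproblem}
For which closed sets $H$ of Lebesgue measure zero is $\F_{\R^{d+1}\setminus H}=\F$?
\end{openproblem}

\end{document}
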